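\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The defect and the nodal count of eigenfunctions on generic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The symmetry conjecture asserts that the positive and negative sets of a Laplace
eigenfunction have asymptotically equal areas. We show that it fails for a
Baire-generic smooth metric among those with an elliptic closed geodesic, on any closed
orientable surface. This includes the generic metric near the round sphere. Along the
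same sequence of eigenfunctions, the number of nodal domains has the largest order
allowed by Courant's theorem. Both facts follow from a description of scaling limits:
every finite sum of plane waves is the local model, on almost all of the surface, of
some sequence of eigenfunctions.
\end{abstract}

\section{Introduction}

Much is known about the nodal geometry of random eigenfunctions, and of eigenfunctions
on surfaces with symmetries. Far less is known for a fixed surface with no special
structure. Let $M$ be a closed connected orientable surface with a smooth metric $g$ and
area $|M|$. Let $\{\varphi_j\}$ be a real orthonormal basis of $L^2(M)$ with
\[
\Delta_g\varphi_j=-\lambda_j^2\varphi_j,\qquad \lambda_1\le\lambda_2\le\dots .
\]
We study two functionals of an eigenfunction $\varphi$. The first is its \emph{defect}
\[
\mathcal D(\varphi)=|\{\varphi>0\}|-|\{\varphi<0\}|=\int_M\sgn\varphi(x)\,dx .
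\]
The second is its \emph{nodal count} $\mathcal N(\varphi)$, the number of components of
$\{\varphi\ne0\}$.

\subsection{Background}

The areas of both $\{\varphi_j>0\}$ and $\{\varphi_j<0\}$ stay bounded away from zero
for $j\ge2$ \cite{DF,Nad}. The \emph{symmetry conjecture} (see \cite{LM,MT}) predicts
that $\mathcal D(\varphi_j)\to0$. It holds on the square torus \cite{MT}, and for random
spherical harmonics \cite{MaWi}. The two-dimensional counterexamples known to us are
flat, and rest on the hexagonal wave studied in \cite{KWY}. They leave open whether the
conjecture holds for generic metrics, or for all metrics of non-vanishing curvature.

Courant's theorem gives $\mathcal N(\varphi_j)\le j$. There is no general lower bound.
A question going back to T.~Hoffmann-Ostenhof asks whether $\mathcal N(\varphi_j)$ is
unbounded, for every surface or at least for a generic one; see \cite{JZ,Zel}.

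\subsection{Statement of the main results}

A closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has non-real
eigenvalues $e^{\pm i\alpha}$. Let $\mathcal E$ be the set of smooth metrics on $M$ with
an elliptic closed geodesic. It is open, and hence a Baire space, in the $C^\infty$
topology. Put $\As(x)=\arcsin x$ for $|x|\le1$ and $\As(x)=\frac\pi2\sgn x$ otherwise,
and define
\begin{equation}\label{eq:delta0}
\delta_0=\frac2{\pi^2}\int_0^{\pi/2}\left[\As\Big(\frac{\cos c}{2\sin(c/2)}\Big)
-\As\Big(\frac{\cos c}{2\cos(c/2)}\Big)\right]dc .
\end{equation}
We show in Lemma \ref{lem:hex} that $\delta_0>1/7$.

\begin{theorem}\label{thm:main}
There is a residual set $\mathcal R\subset\mathcal E$ such that, for every
$g\in\mathcal R$ and every basis $\{\varphi_j\}$, there is a subsequence along which
\[
\lim\frac{|\mathcal D(\varphi_j)|}{|M|}=\delta_0
\qquad\text{and}\qquad
\liminf\frac{\mathcal N(\varphi_j)}{j}\ge\frac{\sqrt3}{2\pi}.
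\]
Moreover, every number in $[0,\delta_0]$ is a limit point of
$|\mathcal D(\varphi_j)|/|M|$.
\end{theorem}

The set $\mathcal E$ is large. Every metric on $S^2$ with curvature $1/4<K\le1$ has a
non-hyperbolic closed geodesic \cite{BTZ}. By Lemma \ref{lem:pert}(a), $\mathcal E$ is
therefore $C^\infty$-dense among the strictly $1/4$-pinched metrics. So \emph{the
conclusions of Theorem \ref{thm:main} hold for a generic metric in a whole neighbourhood
of the round sphere}. On any closed surface, a $C^2$-dense set of metrics has either an
elliptic closed geodesic or an Anosov geodesic flow \cite{CM}. The sphere and the torus
carry no Anosov geodesic flow, so there $\mathcal R$ is $C^2$-dense among all metrics.

We derive Theorem \ref{thm:main} from a result on scaling limits. For
$F\in C^\infty(\R^2)$ not identically zero on the unit disc $B_1$, write
$[F]=F/\|F\|_{L^2(B_1)}$. Let $\varphi$ be an eigenfunction with eigenvalue
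$\lambda^2>0$. Choose uniformly at random a point $x\in M$ and a linear isometry
$\iota:\R^2\to T_xM$. The \emph{local law} $\nu(\varphi)$ is the distribution in
$C^\infty(\R^2)$ of
\[
\big[\,y\mapsto\varphi(\exp_x(\iota y/\lambda))\,\big].
\]
A \emph{trigonometric wave} is a non-zero finite sum
$h(y)=\sum a_i\cos(k_i\cdot y+\alpha_i)$ with $|k_i|=1$. Let $\nu_h$ be the limit, as
$T\to\infty$, of the distribution of $[h(y_0+\omega\,\cdot)]$, where $\omega$ is uniform
in $O(2)$ and $y_0$ is uniform in a disc of radius $T$. By the Kronecker--Weyl theorem
the limit exists, uniformly in the centre of the disc. The translates and rotations of
$h$ lie in a compact set of non-zero analytic functions.

\begin{theorem}\label{thm:law}
There is a residual set $\mathcal R\subset\mathcal E$ with the following property. For
every $g\in\mathcal R$ and every trigonometric wave $h$, there is a sequence of simple
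eigenvalues tending to infinity, with real eigenfunctions $\varphi$, such that
$\nu(\varphi)\to\nu_h$ weakly.
\end{theorem}

\subsection{Previous work}

Marinucci and Wigman \cite{MaWi} found the asymptotic variance of the defect of random
spherical harmonics of even degree. Their argument is our starting point, and we recall
it in Section \ref{sec:on}. Muirhead and Wigman \cite{MuWi} proved that random
eigenfunctions are sign-balanced down to scales close to the wavelength. The imbalance of
the hexagonal wave is due to Kurlberg, Wigman and Yesha \cite{KWY}, and a counterexample
on the three-dimensional torus to Mart\'inez and Torres de Lizaur \cite{MT}.

Recently Wang and Zhang \cite{WZ} proved that curvature forces cubic cancellation. On a
closed surface of nowhere vanishing curvature, they obtain
$\int\varphi_j^3=O(\lambda_j^{-1/6})$. This rules out the hexagonal wave in the $L^2$
sense, and suggests that curvature might also enforce the symmetry conjecture. Theorem
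\ref{thm:main} shows that it does not.

Growth of the nodal count is known for random spherical harmonics \cite{NS}, and for
arithmetic or negatively curved surfaces with a reflection symmetry \cite{GRS,JZ,JJ}. We
know of no earlier proof that $\mathcal N(\varphi_j)$ is unbounded for a residual subset
of an open set of smooth metrics on a closed surface.

Local laws, with a global normalization, were introduced in \cite{ABL,Ing} to formulate
Berry's conjecture. On round spheres and certain flat tori, one can prescribe an
eigenfunction in a ball of wavelength size by using the high multiplicities \cite{EPT}.
In Theorem \ref{thm:law} the eigenvalues are simple, and the prescription covers almost
all of $M$.

We use two classical tools. One is the construction of Gaussian beams \cite{BL,R1,R2}.
The other is the device of changing the coefficients of an equation so that a glued
function solves it exactly, familiar from counterexamples to unique continuation
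\cite{Plis,Mesh}.

\subsection{Overview of the paper}

Section \ref{sec:on} describes the argument informally, and Section \ref{sec:disc}
discusses its scope. The two theorems are proved in Section \ref{sec:proof}. The lemmas
on beams, nets of geodesics and local solutions that the proof uses are collected in
Section \ref{sec:aux}.

\section{On the proof of Theorem \ref{thm:main}}\label{sec:on}

In \cite{MaWi} the variance of the defect is written as an integral of $\arcsin P_l$,
where $P_l$ is the Legendre polynomial, and is evaluated in the Euclidean scaling limit.
The linear term of the arcsine integrates to zero and the other terms are non-negative.
Strict positivity comes from the cubic term,
\[
\int_0^\infty J_0(\psi)^3\psi\,d\psi=\frac2{\pi\sqrt3}.
\]
This integral is $2\pi$ times the density, at the origin, of a sum of three independent
random unit vectors. Thus the first source of defect is a triple of unit frequencies with
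$k_1+k_2+k_3=0$. In a random wave such triples have random phases and produce only
fluctuations. If the phases are locked, as in $\sum\cos(k_i\cdot y)$, they produce a
non-zero mean, again given by an arcsine integral, namely \eqref{eq:delta0}.

On a curved surface the locking survives only over distances $o(\lambda^{-1/3})$, since
curvature adds a cubic term to the sum of the phases. We therefore cut $M$ into cells of
size about $\lambda^{-9/20}$, and start the pattern afresh in each cell. Cutting a wave
off at the wall of its cell creates an error $e$ in the equation. Suppose that the wall
carries another wave $u$, larger by a high power of $\lambda$. Then $e$ can be removed by
a conformal change of the metric of size about $e/u$, which is small in $C^k$. Gaussian
beams have width about $\lambda^{-1/2}$, so they can serve as walls and still occupy a
vanishing part of the area.

The beams must themselves end somewhere, and this leads to four levels, each much smaller
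than the one before:
\begin{enumerate}
\item[(0)] a beam along the elliptic closed geodesic, which has no ends;
\item[(1)] finitely many beams ending on that geodesic, forming a coarse net;
\item[(2)] a fine grid of short beams ending on the coarse net;
\item[(3)] a copy of the prescribed wave in each cell of the grid.
\end{enumerate}
The sum is turned into an exact eigenfunction of a nearby metric. Baire's theorem then
gives metrics for which this happens infinitely often.

\section{Discussion}\label{sec:disc}

The eigenfunctions that we construct have almost all their $L^2$ mass near one closed
geodesic. The defect and the nodal count are decided on the rest of the surface, where
the eigenfunction is very small. This is why Theorem \ref{thm:main} is compatible with
\cite{WZ}: the cubic moment is weighted by the amplitude, and the sign is not.

Each nodal domain contains a local extremum. So for $g\in\mathcal R$ the number of
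critical points of $\varphi_j$ is also at least a constant times $j$ along a subsequence.

Our results concern sparse subsequences and generic metrics. They do not decide the
symmetry conjecture on the round sphere itself. They also say nothing about negatively
curved surfaces, where there is no elliptic geodesic to carry level (0), and where
Berry's conjecture predicts that $\mathcal D(\varphi_j)\to0$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:law}}\label{sec:proof}

Fix unit vectors $k_1,k_2$ at an angle $2\pi/3$, so that $|k_1+k_2|=1$. Write
$a=k_1\cdot y$ and $b=k_2\cdot y$, and for $0\le\tau\le1$ set
\[
h_\tau(y)=\cos a+\cos b+\tau\cos(a+b).
\]
The next lemma is proved at the end of this section.

\begin{lemma}\label{lem:hex}
The mean $m(\tau)$ of $\sgn h_\tau$ over a period is continuous in $\tau$, with $m(0)=0$
and $m(1)=-\delta_0<-1/7$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:law}]
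Take a sequence with $\nu(\varphi)\to\nu_{h_\tau}$. The eigenvalues are simple, so each
$\varphi$ is a multiple of a member of the basis. We have
\[
\frac{\mathcal D(\varphi)}{|M|}=\int\sgn F(0)\,d\nu(\varphi)(F).
\]
The integrand is continuous outside $\{F(0)=0\}$, which is $\nu_{h_\tau}$-null. Hence
$\mathcal D(\varphi)/|M|\to m(\tau)$, and Lemma \ref{lem:hex} gives the statements on the
defect.

Now let $\tau=1$. On the lines $a\in\pi+2\pi\mathbb Z$ and $b\in\pi+2\pi\mathbb Z$ we
have $h_1=-1$. These lines cut the plane into parallelograms of area $8\pi^2/\sqrt3$, and
$h_1=3$ at the centre of each. Fix a large $R$. It follows that, for all $F$ in some open
neighbourhood of the support of $\nu_{h_1}$, the set $\{F>0\}$ has at least
$\sqrt3(R-C)^2/(8\pi)$ components with closure in $B_R$, where $C$ is absolute. The
$\nu(\varphi)$-measure of this neighbourhood tends to $1$.

Integrate over $x\in M$ the number of nodal domains contained in $B(x,R/\lambda)$. Each
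domain is counted on a set of area at most $(1+o(1))\pi R^2\lambda^{-2}$. Therefore
\[
\mathcal N(\varphi)\,\pi R^2\lambda^{-2}\ge(1-o(1))\,|M|\,\frac{\sqrt3\,(R-C)^2}{8\pi}.
\]
Weyl's law gives $j\sim|M|\lambda_j^2/(4\pi)$. Letting $R\to\infty$ completes the proof.
\end{proof}

The main work lies in the following proposition. We call an elliptic closed geodesic
\emph{non-resonant} if it is primitive and $\alpha/\pi$ is irrational.

\begin{proposition}\label{prop:main}
Let $g$ have a non-resonant closed geodesic $\gamma$, let $h$ be a trigonometric wave,
and let $k\in\mathbb N$. For $\lambda$ in a sequence tending to infinity, there are
smooth functions $\rho>0$, and real eigenfunctions $\varphi$ of the metrics $\rho g$ with
eigenvalue $\lambda^2$, such that
\[
\|\rho-1\|_{C^k}\to0\qquad\text{and}\qquad\nu(\varphi)\to\nu_h .
\]
\end{proposition}

We also need two perturbation statements, whose proofs we defer as well.

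\begin{lemma}\label{lem:pert}
\textup{(a)} A metric with a non-hyperbolic closed geodesic is a $C^\infty$-limit of
metrics with a non-resonant one.

\textup{(b)} Let $\varphi$ be a real eigenfunction of $g$ with eigenvalue $\mu>0$. There
are pairs $(g',\varphi')$, arbitrarily $C^\infty$-close to $(g,\varphi)$, such that $\mu$
is a simple eigenvalue of $g'$ with eigenfunction $\varphi'$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:law} assuming Proposition \ref{prop:main}]
The weak topology on probability measures on $C^\infty(\R^2)$ is given by a separable
metric $d$. Choose a countable family $\mathcal H$ of trigonometric waves whose laws are
dense among all the $\nu_h$. For $h\in\mathcal H$ and $n\in\mathbb N$, let
$\mathcal O_{h,n}$ be the set of $g\in\mathcal E$ having a simple eigenvalue larger than
$n$, with an eigenfunction $\varphi$ such that $d(\nu(\varphi),\nu_h)<1/n$.

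A simple eigenvalue and its eigenfunction depend continuously on $g$ in $C^\infty$, and
so does the local law. Hence $\mathcal O_{h,n}$ is open. It is dense in $\mathcal E$, by
Lemma \ref{lem:pert}(a), Proposition \ref{prop:main} and Lemma \ref{lem:pert}(b), applied
in this order. The set $\mathcal R=\bigcap\mathcal O_{h,n}$ has the required property,
by a diagonal argument.
\end{proof}

From now on $P=\Delta_g+\lambda^2$, and we use the scales
\[
\lambda^{-1/2}\ \ll\ s=\lambda^{-12/25}\ \ll\ r=\lambda^{-9/20}.
\]
A function $f$ depending on $\lambda$ is \emph{tempered} if each of its $C^m$ norms is
bounded by a power of $\lambda$. It is \emph{negligible} if each is $O(\lambda^{-K})$ for
every $K$. We write $Jf=|f|+|\nabla f|$, and $E^{\varepsilon}$ for the closed
$\varepsilon$-neighbourhood of a set $E$. All estimates are for large $\lambda$.

\begin{proof}[Proof of Proposition \ref{prop:main}]
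Let $\lambda$ run through the sequence of Lemma \ref{lem:beam}(b). We shall construct
\[
u=u_0+\lambda^{-N_1}u_1+\lambda^{-N_2}u_2+\lambda^{-N_3}u_3,
\]
where $0<N_1<N_2<N_3$ are fixed in Step 4. Let $U_i$ be the sum of the terms of index at
most $i$.

\smallskip\noindent\emph{Step 1: the closed geodesic and the coarse net.}
Let $u_0$ be the real part of the beam along $\gamma$, cut off to $\gamma^{s}$. Then
$Pu_0$ is negligible. Fix $\delta>0$ smaller than one hundredth of the injectivity
radius. Let $\Gamma=\gamma\cup\sigma_1\cup\dots\cup\sigma_n$ be the net of Lemma
\ref{lem:net}. Let $\mathcal S_0$ and $\mathcal S$ be the finite sets of multiple points
of $\gamma$ and of $\Gamma$. For a small fixed $c>0$ put
\[
Z_0=\gamma^{\lambda^{-1/2}}\cap\{\dist(\cdot,\mathcal S_0)\ge c\},\qquad
Z_1=\Gamma^{\lambda^{-1/2}}\cap\{\dist(\cdot,\mathcal S)\ge c\}.
\]
Let $u_1$ be the sum of the real parts of truncated beams along the chords $\sigma_i$,
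one for each chord, with $p=1$ (Lemma \ref{lem:trunc}). The chords end at simple points
of $\gamma$. So, if $c$ is small enough,
\[
Pu_1=e_1+\text{negligible},\qquad \operatorname{supp}e_1\subset Z_0,
\]
with $e_1$ tempered. Near a point of $Z_0$ only one branch of $u_0$ is present. Near a
point of $Z_1$ only one branch of one of the beams making up $U_1$ is present. By
\eqref{eq:core},
\begin{equation}\label{eq:lower}
JU_i\ge\lambda^{-L_i}\quad\text{on }Z_i
\end{equation}
holds for $i=0,1$, with $L_0=1$ and $L_1=N_1+1$.

\smallskip\noindent\emph{Step 2: the fine grid.}
Let $\Lambda$ and the segments $\sigma_x$ be as in Lemma \ref{lem:grid}, and put
$Z_2=\Lambda^{\lambda^{-1/2}}$. Choose a $\lambda^{-3}$-dense set of $O(\lambda^6)$
points $x\in Z_2$. For each of them, let $W$ and $W'$ be the truncated beams along
$\sigma_x$, based at $x$, with $p=1$ and $p=n$. The segment $\sigma_x$ is simple and its
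ends are far from $x$. So at $x$ the vectors $(f,\partial_tf,\partial_nf)$, for
$f=\operatorname{Re}W$, $\operatorname{Im}W$ and $\operatorname{Re}W'$, are
\[
(1,O(1),0),\qquad(0,\lambda+O(1),0),\qquad(0,O(1),1).
\]
They form a matrix with bounded inverse. The second derivatives of these functions near
$x$ are $O(\lambda^2)$, so this remains true within distance $\lambda^{-3}$ of $x$.

List all these real functions as $B_1,B_2,\dots$. Lemma \ref{lem:random}, applied with
$F_0=\lambda^{N_2}U_1$, gives numbers $\tau_j\in[-1,1]$ such that $u_2=\sum\tau_jB_j$
satisfies \eqref{eq:lower} for $i=2$. Here $L_2$ depends on $N_2$ but not on $\lambda$.
By Lemmas \ref{lem:trunc} and \ref{lem:grid}, after decreasing $c$ if necessary,
\[
PU_2=\lambda^{-N_1}e_1+\lambda^{-N_2}e_2+f,\qquad\operatorname{supp}e_2\subset Z_1,
\]
with $e_2$ tempered and $f$ negligible.

\smallskip\noindent\emph{Step 3: the cells.}
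Call the components of $M\setminus\Lambda$ cells. Each cell $\Omega$ has diameter $O(r)$.
Apply Lemma \ref{lem:local} on a disc centred at a point of $\Omega$, whose concentric
half contains $\overline\Omega$. It gives a coordinate $z_\Omega$ and functions
$w_\Omega,v_\Omega$ with $Pw_\Omega=0$ and $Pv_\Omega=-f$. Let $w$ and $v$ be the
functions on $M\setminus\Lambda$ equal to $w_\Omega$ and $v_\Omega$ on each $\Omega$.

Take a tempered function $\chi$ that vanishes near $\Lambda$ and equals $1$ outside
$Z_2$. Set $u_3=\chi\,(w+\lambda^{N_3}v)$, a smooth function on $M$. Then, with no
remainder,
\begin{equation}\label{eq:Pu}
Pu=\lambda^{-N_1}e_1+\lambda^{-N_2}e_2+\lambda^{-N_3}e_3,
\end{equation}
where
\[
e_3=\lambda^{N_3}(1-\chi)f+[\Delta_g,\chi]\,(w+\lambda^{N_3}v)
\]
is supported in $Z_2$.

\smallskip\noindent\emph{Step 4: the conformal change.}
The $C^{k+3}$ norms of all the $u_i$ and $e_i$ are at most $\lambda^A$, with $A\ge1$
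independent of $N_1,N_2,N_3$. Indeed $|\tau_j|\le1$, and $f$ and $v$ are negligible. If
$N_{i+1}\ge L_i+A+1$, then \eqref{eq:lower} gives $Ju\ge\frac12\lambda^{-L_i}$ on $Z_i$,
for $i=0,1,2$. Put
\[
b=-\frac{Pu}{2(u^2+|\nabla u|^2)},
\]
with $b=0$ off the support of $Pu$. Since $e_{i+1}$ is supported in $Z_i$, the function
$b$ is smooth, and
\[
\|b\|_{C^{k+2}}\le\sum_{i=0}^2\lambda^{-N_{i+1}+C_k(A+L_i)} .
\]
The exponent $L_i$ does not depend on $N_{i+1},\dots,N_3$. We may therefore choose $N_1$,
then $N_2$, then $N_3$, so that $\|b\|_{C^{k+2}}\le\lambda^{-2A-3}$.

Set $\varphi=u+bu^2$. From $Pu=-2b(u^2+|\nabla u|^2)$ and
\[
P(bu^2)=u^2Pb+4u\langle\nabla b,\nabla u\rangle+2b|\nabla u|^2+2bu\,\Delta_gu
\]
we obtain
\[
P\varphi=uQ,\qquad Q=uPb+4\langle\nabla b,\nabla u\rangle+2b\,\Delta_gu-2bu .
\]
Define
\[
\rho=1-\frac{Q}{\lambda^2(1+bu)} .
\]
Then $\|\rho-1\|_{C^k}\to0$ and $\Delta_g\varphi+\lambda^2\rho\varphi=0$. In dimension
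two $\Delta_{\rho g}=\rho^{-1}\Delta_g$. So $\varphi$ is an eigenfunction of $\rho g$
with eigenvalue $\lambda^2$.

\smallskip\noindent\emph{Step 5: the local law.}
The sets $Z_i$ and the supports of $u_0,u_1,u_2$ lie within distance $O(s)$ of $O(1/r)$
geodesic segments of bounded length. Let $X$ be the $s$-neighbourhood of their union.
Then
\[
|X|=O(s/r)=O(\lambda^{-3/100}).
\]
Let $x\in\Omega\setminus X$. On $B(x,s/2)$ we have $\rho=1$ and
$\varphi=\lambda^{-N_3}w_\Omega+v_\Omega$. By Lemma \ref{lem:local}, uniformly in $x$ and
$\iota$,
\[
\lambda^{N_3}\varphi(\exp_x(\iota y/\lambda))-h(\lambda z_\Omega(x)+\omega y)\to0
\quad\text{in }C^\infty(\R^2_y).
\]
Here $\omega\in O(2)$ is the orthogonal part of the conformal map
$dz_\Omega\circ\iota$. It is uniformly distributed when $\iota$ is.

Let $\Psi$ be bounded and uniformly continuous on $C^\infty(\R^2)$, and put
\[
G(y_0)=\int_{O(2)}\Psi([h(y_0+\omega\,\cdot)])\,d\omega .
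\]
We have shown that
\[
\int\Psi\,d\nu(\varphi)=\frac1{|M|}\sum_\Omega\int_{z_\Omega(\Omega)}G(\lambda z)\,dz+o(1).
\]
Replace $G$ by its average over discs of radius $T$. This changes the term of $\Omega$ by
at most a constant times the area of the points of $\Omega$ within $2T/\lambda$ of
$\Lambda$. The total change is $O(T/(\lambda r))=o(1)$. The averaged function tends
uniformly to $\int\Psi\,d\nu_h$ as $T\to\infty$. Hence $\nu(\varphi)\to\nu_h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hex}]
The angles $a$ and $c=a+b$ are independent and uniform modulo $2\pi$, and
\[
h_\tau=2\cos(c/2)\cos(a-c/2)+\tau\cos c .
\]
For $\xi>0$, the mean over $\theta$ of $\sgn(\xi\cos\theta+\eta)$ is
$\frac2\pi\As(\eta/\xi)$. Therefore
\[
m(\tau)=\frac2{\pi^2}\int_0^\pi\As\Big(\frac{\tau\cos c}{2\cos(c/2)}\Big)dc .
\]
This is continuous and vanishes at $\tau=0$. Pairing $c$ with $\pi-c$ gives
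$m(1)=-\delta_0$.

The integrand in \eqref{eq:delta0} is non-negative, because $\sin(c/2)\le\cos(c/2)$. For
$c\le2\pi/9$, the argument of the first $\As$ is at least $1$ and that of the second is
at most $1/2$. The integrand is then at least $\pi/3$. So $\delta_0\ge4/27>1/7$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pert}]
(a) We may take the geodesic $\gamma$ primitive. Use Fermi coordinates $(t,n)$ near a
simple point of $\gamma$. Let $q(t)\ge0$ be a non-zero bump function, and let $\zeta$
equal $-q(t)n^2/2$ for small $n$ and vanish outside a small neighbourhood of that point.
For the metric $e^{2\tau\zeta}g$, the curve $\gamma$ is still a unit speed geodesic, with
Jacobi equation $y''+(K+\tau q)y=0$.

Let $T(\tau)\in SL_2(\R)$ be the monodromy, and let $y_1,y_2$ be the fundamental
solutions at $\tau=0$. Then
\[
T'(0)=T(0)E,\qquad
E=\int q\begin{pmatrix}y_1y_2&y_2^2\\-y_1^2&-y_1y_2\end{pmatrix}dt,
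\]
and $\det E>0$ by the Cauchy--Schwarz inequality. By assumption $|\tr T(0)|\le2$. If
$T(0)\ne\pm I$, the traceless part of $T(0)$ is non-zero and has non-negative
determinant, which forces $\tr T'(0)\ne0$. If $T(0)=\pm I$, then
$\tr T(\tau)=\pm(2-\tau^2\det E+O(\tau^3))$. In both cases the values of the trace on any
neighbourhood of $\tau=0$ cover a subinterval of $(-2,2)$. Choose $\tau$ so that
$\alpha/\pi$ is irrational.

(b) Take a ball on which $\varphi\ne0$, and a non-zero smooth $b\ge0$ supported in it.
For small $\tau$ let $\varphi_\tau=(1+\tau b)\varphi$. Let
$\rho_\tau=-\Delta_g\varphi_\tau/(\mu\varphi_\tau)$ on the ball, and $\rho_\tau=1$
elsewhere. Then $\varphi_\tau$ is an eigenfunction of $\rho_\tau g$ with eigenvalue
$\mu$.

Suppose that $\mu$ is multiple for a sequence of non-zero $\tau\to0$. Take real
normalized eigenfunctions $\psi_\tau$ orthogonal to $\varphi_\tau$. Along a subsequence
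they converge to a normalized eigenfunction $\psi\perp\varphi$ of $g$. Integrating the
equation for $\psi_\tau$ against $\psi$ gives $\int(\rho_\tau-1)\psi_\tau\psi=0$. Divide
by $\tau$ and pass to the limit:
\[
0=\int\frac{\psi^2}{\varphi}\,(\Delta_g+\mu)(b\varphi)
=\int b\varphi\,(\Delta_g+\mu)\frac{\psi^2}{\varphi}
=2\int b\,\varphi^2\Big|\nabla\frac\psi\varphi\Big|^2 .
\]
So $\psi$ is a multiple of $\varphi$ on an open set, and hence on $M$ by unique
continuation. This contradicts $\psi\perp\varphi$.
\end{proof}

\section{Gaussian beams and geodesic nets}\label{sec:aux}

We first recall the construction of Gaussian beams. Fermi coordinates $(t,n)$ along a
unit speed geodesic define an immersion of a strip into $M$, or of an annulus if the
geodesic is closed. We give the strip the pulled-back metric. A compactly supported
function on it is viewed as a function on $M$ by summing over preimages, which we call
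its branches. This operation commutes with $P$.

\begin{lemma}[Gaussian beams \cite{BL,R1,R2}]\label{lem:beam}
\textup{(a)} Let a geodesic segment with a base point $t=0$ be given, and let $p(n)$ be
either $1$ or $n$. There is a function $W=e^{i\lambda\Phi}a$ on the strip, with $PW$
negligible, such that:
\begin{itemize}
\item $\Phi$ is smooth and independent of $\lambda$, with $\Phi(t,0)=t$,
$\partial_n\Phi(t,0)=0$ and $\operatorname{Im}\Phi\ge cn^2$;
\item $a$ is bounded in every $C^m$, and $a(0,n)=p(n)+O(n^2)$;
\item if $p=1$, then $|a(t,0)|\ge c$ for all $t$.
\end{itemize}
The estimates are uniform over compact families of segments and base points.

\textup{(b)} Let $\gamma$ be a non-resonant closed geodesic. For $\lambda$ in a sequence
tending to infinity, there is a function $W$ on the annulus with $PW$ negligible. Locally
in $t$ it has the form $e^{i\lambda\Phi}a$, with $\Phi$ as in \textup{(a)}, $a$ bounded
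in every $C^m$, and $|a(t,0)|\ge c$.
\end{lemma}

Since $\lambda s^2=\lambda^{1/25}$, we may cut $W$ off between $|n|=s/2$ and $|n|=s$ with
a negligible error. In case (b), and in case (a) with $p=1$, we have $|W|\asymp1$ and
$\partial_tW=i\lambda W+O(\lambda^{1/2})$ for $|n|\le\lambda^{-1/2}$. Hence
\begin{equation}\label{eq:core}
J(\operatorname{Re}W)\ge c'>0\qquad\text{for }|n|\le\lambda^{-1/2}.
\end{equation}

A point of a finite union of geodesic arcs is \emph{simple} if, near it, the union is a
single embedded arc traversed once. The other points are \emph{multiple}.

\begin{lemma}\label{lem:trunc}
Let $\Sigma$ be a fixed finite union of geodesic arcs. Let $\sigma$ be a geodesic segment
that meets $\Sigma$ transversally at both its ends, at simple points. The beam along
$\sigma$ can be truncated to a tempered function $W$ supported in $\sigma^{Cs}$, such
that:
\begin{itemize}
\item $W$ is unchanged on the part of the strip with $|n|\le s/2$ at distance more than
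$Cs$ from the ends;
\item $PW=e+\text{negligible}$, where $e$ is tempered and supported in
$\Sigma^{\lambda^{-1/2}}$, within distance $Cs$ of the ends.
\end{itemize}
The estimates are uniform if the length of $\sigma$ is bounded, and the angles at the
ends and the distances from the ends to the multiple points are bounded below.
\end{lemma}

\begin{proof}
Construct the beam on a slightly longer segment and cut it off to $|n|\le s$. Near each
end of the strip, let $d$ be the signed distance to the branch of $\Sigma$ through that
end, positive on the side of $\sigma$. Multiply there by $\kappa(\lambda^{1/2}d)$, where
$\kappa$ is smooth, vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. The
commutator with $P$ is supported where $|d|\le\lambda^{-1/2}$ and $|n|\le s$. By
transversality this set lies within $Cs$ of the end.
\end{proof}

A \emph{chord} of $\gamma$ is a geodesic segment whose ends are simple points of $\gamma$
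and whose interior does not meet $\gamma$. It is transversal to $\gamma$ at both ends.

\begin{lemma}\label{lem:net}
For every $\delta>0$ there are finitely many distinct chords $\sigma_i$ such that
$\Gamma=\gamma\cup\bigcup\sigma_i$ has finitely many multiple points, and every component
of $M\setminus\Gamma$ has diameter less than $\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of unit vectors whose geodesic crosses $\gamma$ transversally
at some time. It is open and invariant under the geodesic flow. It contains a vector at
every $x\in M$: if $x\notin\gamma$, take the direction of a shortest path to $\gamma$.

By Poincar\'e recurrence, the geodesic of almost every vector in $\mathcal U$ crosses
$\gamma$ at arbitrarily large positive and negative times. The vectors whose geodesic
passes through a multiple point of $\gamma$, or equals $\gamma$, form a null set. So for
a dense subset of $\mathcal U$ the geodesic is a concatenation of chords.

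Given $x$, choose two non-parallel vectors of $\mathcal U$ at $x$. Surround $x$ by a
geodesic quadrilateral of diameter less than $\delta$, whose sides are nearly parallel to
these two vectors. If it is small enough, its sides are tangent to vectors of
$\mathcal U$. After a small perturbation, each side is contained in finitely many chords.
The interiors of finitely many such quadrilaterals cover $M$. Take the chords that arise.
Every component of $M\setminus\Gamma$ meets one of these interiors, and so lies inside
it.

Two geodesic arcs of finite length either share a subarc or meet in finitely many points.
Distinct chords cannot share a subarc, and a chord cannot retrace itself, because chords
stop at their first meeting with $\gamma$. As $\gamma$ is primitive, $\Gamma$ has
finitely many multiple points.
\end{proof}

\begin{lemma}\label{lem:grid}
Let $100\delta$ be less than the injectivity radius. Let $\Gamma$ be as in Lemma
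\ref{lem:net}, with set of multiple points $\mathcal S$. There is a union $\Lambda$ of
$O(1/r)$ geodesic segments of bounded length such that:
\begin{enumerate}
\item[(i)] every component of $M\setminus\Lambda$ has diameter $O(r)$;
\item[(ii)] every $x\in\Lambda^{\lambda^{-1/2}}$ lies on a simple geodesic segment
$\sigma_x$ whose ends are on $\Gamma$, at distance at least $\delta/2$ from $x$; the
angles with $\Gamma$ at the ends, and the distances from the ends to $\mathcal S$, are
bounded below uniformly in $x$ and $\lambda$;
\item[(iii)] the union of all the $\sigma_x$ lies within distance $O(\lambda^{-1/2})$ of
$O(1/r)$ geodesic segments of bounded length.
\end{enumerate}
\end{lemma}

\begin{proof}
By a ray from $q$ we mean a geodesic of length $12\delta$ starting at $q$. Call $q$ a
\emph{pole} if no ray from $q$ shares a subarc with $\Gamma$ or contains two points of
$\mathcal S$. All points outside a finite union of geodesic arcs are poles.

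By Lemma \ref{lem:net}, every closed subarc of length $\delta$ of a ray meets $\Gamma$.
Hence a ray from a pole crosses $\Gamma$ at least twice at times in $(0,7\delta/2)$, and
at least twice at times in $(15\delta/2,12\delta)$. All these crossings are transversal,
and at most one is in $\mathcal S$. So each of the two time intervals contains a crossing
at a simple point. Such crossings persist for nearby rays. By compactness of the circle
of rays, they can be chosen with angles and distances to $\mathcal S$ bounded below.

For each $x_0\in M$, choose two poles at distance between $5\delta$ and $6\delta$ from
$x_0$, in non-parallel directions. The polar angles about these poles are coordinates
near $x_0$, and their level curves are pieces of rays. Choose a closed coordinate
rectangle in $B(x_0,\delta/2)$ with $x_0$ in its interior. Finitely many of these
rectangles cover $M$. Divide each of them into coordinate rectangles with sides
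comparable to $r$, and let $\Lambda$ be the union of all the sides. Every component of
$M\setminus\Lambda$ lies in one small rectangle, which gives (i).

Let $x$ be within $\lambda^{-1/2}$ of a side lying on a ray from the pole $q$. The ray
from $q$ through $x$ reaches $x$ at a time in $[4\delta,7\delta]$, and stays within
$O(\lambda^{-1/2})$ of the first ray. Let $\sigma_x$ be its portion between the two
crossings chosen above. This gives (ii) and (iii).
\end{proof}

Where several beams of the same size meet, their sum could vanish together with its
gradient. These are three conditions on two variables, so a random choice of coefficients
avoids them.

\begin{lemma}\label{lem:random}
Let $Z\subset M$, and let $F_0,B_1,B_2,\dots$ be finitely many real functions with
\[
\|F_0\|_{C^2}+\sum_j\|B_j\|_{C^2}\le\lambda^A,\qquad A\ge0 .
\]
Suppose that, at each $x\in Z$, three of the vectors $(B_j(x),\nabla B_j(x))\in\R^3$ form
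a matrix whose inverse has norm at most $C_0$. Then, for large $\lambda$, there are
$\tau_j\in[-1,1]$ such that $F=F_0+\sum\tau_jB_j$ satisfies $JF\ge\lambda^{-2A-1}$ on
$Z$.
\end{lemma}

\begin{proof}
Choose the $\tau_j$ independently and uniformly. For every choice, the function
$|(F,\nabla F)|$ has Lipschitz constant at most $C\lambda^A$. Let
$\eta=\lambda^{-3A-1}$, and take an $\eta$-dense subset of $Z$ with $O(\eta^{-2})$
points.

At any one of these points, condition on all but the three relevant coefficients. The
vector $(F,\nabla F)$ then has a bounded density. So its norm is at most
$(C+1)\lambda^A\eta$ with probability $O(\lambda^{3A}\eta^3)$. The sum of these
probabilities is $O(\lambda^{3A}\eta)=O(1/\lambda)$. Outside this event,
$JF\ge\lambda^A\eta$ on all of $Z$.
\end{proof}

It remains to solve the equation inside a cell. This is where we need the cells to be
small.

\begin{lemma}\label{lem:local}
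Fix $C_0>0$, a trigonometric wave $h$, and a negligible real function $f$. Around each
point of $M$ there is a coordinate $z$, centred at that point, in which
$g=\beta(z)|dz|^2$ with $\beta=1+O(|z|^2)$. On the disc $D=\{|z|<C_0r\}$ there are real
solutions of $Pw=0$ and $Pv=-f$ such that, on $\frac12D$:
\begin{itemize}
\item $v$ is negligible;
\item the function $y\mapsto w(y/\lambda)-h(y)$ tends to zero uniformly, with all its
derivatives.
\end{itemize}
All estimates, including bounds for the derivatives of the charts, are uniform in the
centre.
\end{lemma}

\begin{proof}
Start from a finite isothermal atlas. Translate and dilate the coordinate so that
$\beta(0)=1$. Then remove the linear term of $\beta$ by a holomorphic change
$z\mapsto z+az^2$.

Let $\Delta_0$ be the Euclidean Laplacian. The operator $\Delta_0+\lambda^2$ has the real
fundamental solution $\frac14Y_0(\lambda|z|)$, and $|Y_0(\psi)|\le C\psi^{-1/2}$ for all
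$\psi>0$. So the corresponding integral operator $\mathcal G$ on $L^\infty(D)$ has norm
$O(\lambda^{-1/2}r^{3/2})$. The operator
$\mathcal Kw=\lambda^2\mathcal G((\beta-1)w)$ therefore has norm
\[
O(\lambda^{3/2}r^{7/2})=O(\lambda^{-3/40}).
\]
Define
\[
w=(I+\mathcal K)^{-1}h(\lambda\,\cdot),\qquad v=-(I+\mathcal K)^{-1}\mathcal G(\beta f).
\]
Since $\beta P=\Delta_0+\lambda^2\beta$, these functions solve the stated equations. In
the supremum norm on $D$, we have $w-h(\lambda\,\cdot)=O(\lambda^{-3/40})$, and
$v=O(\lambda^{-K})$ for every $K$. The bounds on derivatives follow from interior
elliptic estimates on discs of radius $1/\lambda$.
\end{proof}

\end{document}
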